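\documentclass[reqno]{amsart}
\usepackage{amssymb,mathtools}
\usepackage{hyperref}

\def\bC{\mathbb{C}}
\def\bR{\mathbb{R}}
\def\bT{\mathbf{T}}
\def\cB{\mathcal{B}}
\def\cH{\mathcal{H}}
\def\cK{\mathcal{K}}
\def\cL{\mathcal{L}}
\def\cT{\mathcal{T}}
\def\fS{\mathfrak{S}}
\def\fB{\mathfrak{B}}
\def\ii{\mathrm{i}}
\def\id{\mathrm{id}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\re}{Re}
\newcommand{\kb}[2]{|#1\rangle\langle #2|}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Generic quantum dynamical semigroups]{Minimal self-joinings of generic quantum dynamical semigroups}
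\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A quantum dynamical semigroup is a strongly continuous semigroup of trace-preserving completely positive maps on the trace class. Its noise is described by an Arveson product system. The usual constructions of such semigroups start from an evolution that preserves pure states and then add jumps to it.

In this paper we show that a generic dynamical semigroup, in the sense of Baire category, has no decomposition of this kind. It dominates no completely positive semigroup except its scalar multiples, and the domain of its generator contains no operator of rank one. These facts follow from a rigidity theorem: for a generic tuple of dynamical semigroups, every non-zero morphism between tensor products of their product systems is a multiple of a permutation of the factors. In particular, the generic product system is of type III, is prime and has no proper subsystem, which answers a question of Skeide. We also give an elementary explicit semigroup of type III that satisfies detailed balance and whose generator has no state of finite entropy in its domain.
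\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{SEC1}

Let $\cH$ be a separable infinite-dimensional Hilbert space. A \emph{channel} is a trace-preserving completely positive map on the trace class $\cT(\cH)$, and a \emph{dynamical semigroup} is a strongly continuous semigroup $T=(T_t)_{t\geq 0}$ of channels. By \cite{GKS76,L76}, a bounded generator of such a semigroup has the form
\begin{equation}\label{eq:GKLS}
\cL\rho=G\rho+\rho G^*+\sum_q M_q\rho M_q^*,\qquad G+G^*+\sum_q M_q^*M_q=0.
\end{equation}
The first two terms generate a \emph{no-event semigroup}, i.e., a semigroup $\rho\mapsto C_t\rho C_t^*$ where $(C_t)$ is a strongly continuous contraction semigroup on $\cH$. The last term adds jumps to it. Consequently, $T$ \emph{dominates} the no-event semigroup, which means that their difference is completely positive at every time.

Much less is known about unbounded generators. Davies' construction of minimal solutions \cite{D77} gives a meaning to \eqref{eq:GKLS} for unbounded coefficients, and the resulting semigroups are called \emph{standard}. Holevo \cite{H18} and Siemon, Holevo and Werner \cite{SHW17} obtained non-standard semigroups by restarting a standard one after an explosion. These examples still dominate a no-event semigroup, and their generators still have many pure states in their domains. The structure theory in \cite{D79,AB15,SHW17} is built on such pure states. It is remarked in \cite[\S II]{SHW17} that a no-event part might be missing altogether, and Alazzawi and Baumgartner \cite{AB15} ask for a normal form of non-standard generators.

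A second approach goes through dilations. Bhat \cite{B96} associated with each dynamical semigroup an \emph{Arveson system}, a continuous tensor product of Hilbert spaces \cite{A03}. A dominated no-event semigroup yields a factorizable section of this system, called a \emph{unit}. Systems without units, and the semigroups that have them as their product systems, are said to be of \emph{type III}. The first example is due to Powers \cite{P87}. Further families were constructed by Tsirelson \cite{T03}, by Izumi and Srinivasan \cite{IS08}, and recently by Floricel \cite{F26}. These works produce product systems or $E_0$-semigroups, that is, semigroups of endomorphisms. Skeide \cite{S10} pointed out that no \emph{nontrivial} dynamical semigroup of type III was known, the trivial ones being $E_0$-semigroups and their tensor products with semigroups that have units. He reduced the construction of one to a question that he left open:
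\begin{quote}
Is there an Arveson system of type III that does not factor as a tensor product? Is there one such that none of its subsystems factors?
\end{quote}
A system that does not factor is called \emph{prime}. Among systems with units, uncountably many prime ones were found by Jankowski, Markiewicz and Powers \cite{JMP}.

In this paper, we answer both questions affirmatively, and we show that these properties are the typical ones. Our main result, Theorem~\ref{THM21}, determines all morphisms between all finite tensor products of the product systems of a generic tuple of dynamical semigroups. Up to scalars, they are the permutations of equal factors. It follows that the generic product system is prime of type III and has no proper subsystem. We also obtain all automorphisms and all tensor factorizations of its tensor powers. As for generators, a generic semigroup dominates only its own scalar multiples, and no operator of rank one belongs to the domain of its generator. Hence any normal form that starts from a no-event part, or from pure states in the domain, can describe only a meagre set of semigroups.

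These results are proved by a category argument, which does not exhibit a particular prime system. We complement them with an explicit example (Theorem~\ref{THM24}). It is a nontrivial semigroup of type III with detailed balance, and every non-zero operator in the domain of its generator has infinite rank.

The rest of the paper is arranged as follows. Section~\ref{SEC2} states the results and explains the idea of the proof. Section~\ref{SEC3} translates morphisms into \emph{corners}, which form compact sets. Section~\ref{SEC4} treats the explicit example. Section~\ref{SEC5} describes the corners of bounded generators, and Section~\ref{SEC6} approximates bounded generators by generators with one jump operator. The category argument is given in Section~\ref{SEC7}, and its consequences are drawn in Section~\ref{SEC8}. A singular perturbation estimate is proved in Appendix~\ref{APPA}.

\subsection*{Notations}
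Hilbert spaces are complex and separable, and inner products are linear in the second variable. We write $\cB(K)$ for the bounded operators on $K$, and $\cT(K',K)$ for the trace-class operators from $K'$ to $K$, with norm $\|\cdot\|_1$. We identify $\cT(\bC,K)$ with $K$. A \emph{state} is a positive operator of trace one. Maps on $\cT(K',K)$ converge \emph{strongly} if they converge pointwise in $\|\cdot\|_1$. The partial trace over a tensor factor $F$ is denoted by $\Tr_F$. The only dynamical semigroup on the Hilbert space $\bC$ is denoted by $\mathbf 1$. The value of a constant $C$ may change from line to line.

\section{Main results and heuristics}\label{SEC2}

\subsection{Product systems}

A \emph{dilation} of a channel $\Phi$ on $\cT(K)$ is an isometry $V:K\to K\otimes F$ such that $\Phi\rho=\Tr_F V\rho V^*$. Its \emph{slices} are the vectors $v(a,\varphi):=(\langle a|\otimes 1)V\varphi\in F$ with $a,\varphi\in K$. They satisfy
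\begin{equation}\label{eq:gram}
\ip{v(b,\psi)}{v(a,\varphi)}=\ip{a}{\Phi(\kb{\varphi}{\psi})b}.
\end{equation}

An \emph{Arveson system} is a measurable family $E=(E_t)_{t>0}$ of Hilbert spaces with measurable associative unitary identifications $E_s\otimes E_t=E_{s+t}$. We allow the \emph{trivial} system $E_t=\bC$. In every other system all fibres are infinite-dimensional. A \emph{unit} is a measurable family of non-zero vectors $u_t\in E_t$ with $u_{s+t}=u_s\otimes u_t$. By a \emph{morphism} $D:E\to E'$ we mean a family of contractions $D_t:E_t\to E'_t$ with $D_{s+t}=D_s\otimes D_t$. We do not require morphisms to be measurable. Isomorphisms and automorphisms are the measurable unitary morphisms.

We use the following result of \cite{B96}; see also \cite{BS00}. For every dynamical semigroup $T$ on $K$, there are an Arveson system $E$ and dilations $V_t:K\to K\otimes E_t$ of $T_t$ such that
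\begin{itemize}
\item[(a)] $V_{s+t}=(V_s\otimes 1)V_t$ for all $s,t>0$;
\item[(b)] $E_t$ is the closed span of the products $x_1\otimes\cdots\otimes x_n$, where $x_j$ is a slice of $V_{t_j}$ and $t_1+\cdots+t_n=t$.
\end{itemize}
This system is unique up to isomorphism and is called the \emph{product system of $T$}. Some authors reverse the order of the tensor factors, which affects none of our statements.

\subsection{Generic semigroups}

Let $\fS$ be the set of all dynamical semigroups on $\cH$, with the topology of strong convergence, uniformly on bounded time intervals. If $(\rho_n)$ is dense in the unit ball of $\cT(\cH)$, then
\[
\sum_{n\geq 1}2^{-n}\sup_{t\leq n}\|T_t\rho_n-T'_t\rho_n\|_1
\]
is a complete separable metric for this topology. A property is \emph{generic} if it holds on a dense $G_\delta$ set.

Let $\bT=(T^1,\dots,T^r)\in\fS^r$, with product systems $E^1,\dots,E^r$. For a word $\alpha=(\alpha_1,\dots,\alpha_l)$ in the letters $1,\dots,r$, set
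\[
T^\alpha:=T^{\alpha_1}\otimes\cdots\otimes T^{\alpha_l},\qquad E^\alpha:=E^{\alpha_1}\otimes\cdots\otimes E^{\alpha_l}.
\]
Letters may be repeated. The empty word gives $\mathbf 1$ and the trivial system. A \emph{matching} from $\alpha$ to $\beta=(\beta_1,\dots,\beta_k)$ is a bijection $\sigma:\{1,\dots,l\}\to\{1,\dots,k\}$ with $\beta_{\sigma(q)}=\alpha_q$ for all $q$. Moving the $q$-th factor to the place $\sigma(q)$ defines an isomorphism $U^\sigma:E^\alpha\to E^\beta$.

\begin{theorem}\label{THM21}
Let $r\geq 1$. A generic $\bT\in\fS^r$ has the following property. For all words $\alpha,\beta$ and every non-zero morphism $D:E^\alpha\to E^\beta$, there are a matching $\sigma$ from $\alpha$ to $\beta$ and scalars $z_t$ with $z_{s+t}=z_sz_t$ such that
\[
D_t=z_tU^\sigma_t,\qquad t>0.
\]
\end{theorem}

A non-trivial system is \emph{prime} if it is not isomorphic to a tensor product of two non-trivial systems. The first assertion below answers Skeide's questions.

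\begin{corollary}\label{COR22}
\begin{itemize}
\item[\rm(1)] The product system $E$ of a generic $T\in\fS$ is of type III, is prime, and has no non-zero subsystem other than $E$.
\item[\rm(2)] For generic $T$ and every $k\geq1$, the automorphism group of $E^{\otimes k}$ is the direct product of $\bR$ and the symmetric group on $k$ letters.
\item[\rm(3)] For generic $\bT\in\fS^r$, every factorization $E^\alpha\cong X\otimes Y$ splits the given factors. That is, there is a set $I\subset\{1,\dots,l\}$ such that, for all $t$, the algebra $1\otimes\cB(Y_t)$ corresponds to the algebra of all bounded operators on the factors $E_t^{\alpha_q}$, $q\in I$.
\item[\rm(4)] There is a family of continuum many prime systems of type III such that two finite tensor products of its members are isomorphic only if they have the same factors with the same multiplicities.
\end{itemize}
\end{corollary}

The same proof gives information on the semigroup itself.

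\begin{theorem}\label{THM23}
A generic $T\in\fS$, with generator $\cL$, has the following properties.
\begin{itemize}
\item[\rm(1)] Every strongly continuous semigroup of completely positive maps dominated by $T$ equals $(e^{-ct}T_t)_{t\geq0}$ for some $c\geq 0$.
\item[\rm(2)] $T$ does not dominate any no-event semigroup.
\item[\rm(3)] $\dom\cL$ contains no operator of rank one.
\end{itemize}
\end{theorem}

\subsection{An explicit semigroup}

For $\rho\in\cT(\cH)$ with singular values $s_1\geq s_2\geq\cdots$, put $d_k(\rho):=\sum_{j>k}s_j$. This is the distance in $\|\cdot\|_1$ from $\rho$ to the operators of rank at most $k$.

\begin{theorem}\label{THM24}
Let $(\varepsilon_k)$ be a sequence of positive numbers tending to $0$. There is a semigroup $T\in\fS$, given by \eqref{eq:explicit}, with the following properties.
\begin{itemize}
\item[\rm(1)] $T$ has a faithful invariant state $\pi$, and each $T_t^*$ is symmetric for the inner product $\Tr(\pi X^*Y)$ on $\cB(\cH)$.
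\item[\rm(2)] For every state $\rho$ and $0<t\leq 1$, the largest eigenvalue of $T_t\rho$ is at most $1-\sqrt t/10$.
\item[\rm(3)] Every non-zero $\rho$ in the domain of the generator satisfies $\limsup_k d_k(\rho)/\varepsilon_k=\infty$. In particular, it has infinite rank.
\item[\rm(4)] $T$ is of type III and does not dominate any no-event semigroup. Moreover, $T^*$ is not an $E_0$-semigroup, and no $E_0$-semigroup on an infinite-dimensional space is a tensor factor of it.
\end{itemize}
\end{theorem}

A state of entropy $S$ has $s_j\leq 1/j$, and hence $d_k(\rho)\leq S/\log(k+1)$. So for $\varepsilon_k=1/\log(k+1)$, every state in the domain of the generator has infinite entropy.

\subsection{Heuristics}

The product system of \eqref{eq:GKLS} is a Fock space whose particles record the jumps. It has many morphisms, because the particles of each kind can be damped, rotated or displaced independently.

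We replace a jump of the $j$-th kind by a jump that sends an auxiliary death chain to the level $j$. This chain runs down to $0$ very fast and emits one particle at each step. All particles are now of the same kind, and the kind of the original jump is recorded in the length of a burst. Suppose that a morphism between tensor products acts on single particles by a contraction matrix $(A_{pq})$. It then acts on bursts of length $j$ by the entrywise power $(A_{pq}^j)$, and displacements do not affect bursts of length at least two.

Next we add idle bursts of lengths two and three at a high rate. They leave the semigroup unchanged. However, a morphism survives them only if it nearly preserves both kinds of bursts, and this forces $A$ to be close to a permutation matrix. Finally, a compactness argument shows that having a morphism that is visibly different from the multiples of permutations is a closed condition. Baire's theorem then turns approximate rigidity into exact rigidity.

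\subsection{Comparison with Markov chains and ergodic theory}

A semigroup without a no-event part is the analogue of a Markov chain all of whose states are instantaneous. The example in Theorem~\ref{THM24} combines the infinite product in Blackwell's chain of this kind \cite{B58} with the mixtures of conditional expectations that define hierarchical Laplacians \cite{BGPW14}. Infinite products are also the source of the type III systems in \cite{F26}.

The property in Theorem~\ref{THM21} is modelled on Rudolph's \emph{minimal self-joinings} of a measure-preserving transformation \cite{R79}. Category arguments of this kind go back to Halmos \cite{H44}. For other classes of semigroups, see \cite{EM13,D26}.

\section{Corners}\label{SEC3}

The following notion is due to Powers \cite{P03}, who defines it through completely positive $2\times2$ block maps.

\begin{definition}
Let $\Phi,\Phi'$ be channels with dilations $V:K\to K\otimes F$ and $V':K'\to K'\otimes F'$. A \emph{corner} of $(\Phi,\Phi')$ is a map on $\cT(K',K)$ of the form
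\begin{equation}\label{eq:corner}
\gamma\rho=\Tr_{F'}\big[(1\otimes D)V\rho V'^*\big],
\end{equation}
where $D:F\to F'$ is a contraction.
\end{definition}

Every corner is a contraction. In terms of slices, \eqref{eq:corner} reads
\begin{equation}\label{eq:slices}
\ip{a}{\gamma(\kb{\varphi}{\varphi'})a'}=\ip{v'(a',\varphi')}{Dv(a,\varphi)}.
\end{equation}

\begin{lemma}\label{LM32}
\begin{itemize}
\item[\rm(1)] A bounded linear map $\gamma$ on $\cT(K',K)$ is a corner of $(\Phi,\Phi')$ if and only if, for all finite families of vectors,
\begin{equation}\label{eq:CS}
\begin{aligned}
&\Big|\sum_{i,j}\ip{a_i}{\gamma(\kb{\varphi_i}{\varphi'_j})a'_j}\Big|^2\\
&\qquad\leq\Big(\sum_{i,j}\ip{a_i}{\Phi(\kb{\varphi_i}{\varphi_j})a_j}\Big)\Big(\sum_{i,j}\ip{a'_i}{\Phi'(\kb{\varphi'_i}{\varphi'_j})a'_j}\Big).
\end{aligned}
\end{equation}
In particular, the set of corners does not depend on the dilations.
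\item[\rm(2)] If $\gamma_i$ is a corner of $(\Phi_i,\Phi'_i)$ for $i=1,2$, then $\gamma_1\gamma_2$ is a corner of $(\Phi_1\Phi_2,\Phi'_1\Phi'_2)$.
\item[\rm(3)] Let $\Phi_n\to\Phi$ and $\Phi'_n\to\Phi'$ strongly, and let $\gamma_n$ be a corner of $(\Phi_n,\Phi'_n)$. Then a subsequence of $(\gamma_n)$ converges strongly to a corner of $(\Phi,\Phi')$.
\end{itemize}
\end{lemma}
\begin{proof}
(1) Put $x=\sum_i v(a_i,\varphi_i)$ and $x'=\sum_j v'(a'_j,\varphi'_j)$. By \eqref{eq:gram}, the right-hand side of \eqref{eq:CS} is $\|x\|^2\|x'\|^2$. Necessity therefore follows from \eqref{eq:slices}. Conversely, \eqref{eq:CS} shows that the sum on its left-hand side depends only on $x'$ and $x$, and defines a sesquilinear form of norm at most one on the spans of the slices. This form is represented by a contraction $D$, which satisfies \eqref{eq:slices}.

(2) Use the dilations $(V_1\otimes1)V_2$ and $(V'_1\otimes 1)V'_2$, and the contraction $D_1\otimes D_2$.

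(3) Let $\varphi,\varphi'$ be unit vectors and let $Q$ be a projection of finite rank. By \eqref{eq:corner},
\[
\|(1-Q)\gamma_n(\kb{\varphi}{\varphi'})\|_1^2\leq\|((1-Q)\otimes1)V_n\varphi\|^2=\Tr\big[(1-Q)\Phi_n(\kb\varphi\varphi)\big].
\]
Since $\Phi_n(\kb\varphi\varphi)$ converges in $\|\cdot\|_1$, the right-hand side tends to $0$ uniformly in $n$ as $Q\uparrow 1$. The same holds for multiplication on the right. Hence the bounded sequence $\gamma_n(\kb{\varphi}{\varphi'})$ is relatively compact in $\cT(K',K)$. A diagonal argument gives a strongly convergent subsequence, and \eqref{eq:CS} passes to the limit.
\end{proof}

For dynamical semigroups $T,T'$ and $t>0$, define the set of \emph{divisible corners} by
\[
\Gamma_t(T,T'):=\bigcap_{j\geq1}\big\{\delta^j:\ \delta\text{ is a corner of }(T_{t/j},T'_{t/j})\big\}.
\]

\begin{lemma}\label{LM33}
Let $T^{(n)}\to T$ and $T'^{(n)}\to T'$ strongly, uniformly on bounded time intervals, and let $t_n\to t>0$. Suppose that for every $j$ and all large $n$, the map $\gamma_n$ is the $j$-th power of a corner of $(T^{(n)}_{t_n/j},T'^{(n)}_{t_n/j})$. Then a subsequence of $(\gamma_n)$ converges strongly to an element of $\Gamma_t(T,T')$.
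\end{lemma}
\begin{proof}
Write $\gamma_n=\delta_{n,j}^j$. By Lemma~\ref{LM32}~(3), there is one subsequence along which, for every $j$, $\delta_{n,j}$ converges strongly to a corner $\delta_j$ of $(T_{t/j},T'_{t/j})$. Multiplication of contractions is strongly continuous, so $\gamma_n\to\delta_j^j$ for every $j$.
\end{proof}

We now relate corners to morphisms. By property (a), the slices of $V_t$ satisfy
\[
v_{s+t}(a,\varphi)=\sum_b v_s(a,b)\otimes v_t(b,\varphi),
\]
where $b$ runs through an orthonormal basis. So the closed span of the products of slices along a partition of $[0,t]$ increases when the partition is refined. Passing to common refinements, we see that (a) and (b) are preserved under tensor products. Thus $E^\alpha$ is the product system of $T^\alpha$.

\begin{lemma}\label{LM34}
Let $D$ be a morphism from the product system of $T$ to that of $T'$, and let $\gamma_t$ be the corner given by $V_t$, $V'_t$ and $D_t$. Then $\gamma_{s+t}=\gamma_s\gamma_t$ and $\gamma_t\in\Gamma_t(T,T')$. The family $(\gamma_t)_{t>0}$ determines $D$.
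\end{lemma}
\begin{proof}
The first two assertions follow from (a), as in Lemma~\ref{LM32}~(2). For products of slices along the same partition,
\[
\ip{x'_1\otimes\cdots\otimes x'_n}{D_t(x_1\otimes\cdots\otimes x_n)}=\prod_j\ip{x'_j}{D_{t_j}x_j},
\]
and each factor is determined by $\gamma_{t_j}$ through \eqref{eq:slices}. By (b) and common refinement, these numbers determine $D_t$.
\end{proof}

\begin{corollary}\label{COR35}
Suppose that $\Gamma_t(T,\mathbf 1)=\{0\}$ for all $t>0$. Then $T$ is of type III, it does not dominate any no-event semigroup, and the domain of its generator contains no operator of rank one.
\end{corollary}
\begin{proof}
A unit $u$ gives the non-zero morphism $D_t=\langle u_t|/\|u_t\|$ into the trivial system. This is impossible by Lemma~\ref{LM34}. If $T$ dominates $\rho\mapsto C_t\rho C_t^*$, then $C_t$ satisfies \eqref{eq:CS} for the pair $(T_t,\id_\bC)$. Hence $C_t\in\Gamma_t(T,\mathbf 1)=\{0\}$, which contradicts strong continuity at $0$.

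Finally, suppose that $\kb\varphi\psi$ is in the domain, where $\varphi,\psi$ are unit vectors. Then $\|T_h(\kb\varphi\psi)-\kb\varphi\psi\|_1\leq ch$ for some $c>0$ and all $h>0$. Following an idea of Davies \cite{D79}, define $C_hx:=T_h(\kb x\psi)\psi$. By \eqref{eq:gram},
\[
\ip a{C_hx}=\ip{v_h(\psi,\psi)}{v_h(a,x)}.
\]
Since $\|v_h(\psi,\psi)\|\leq1$, the operator $C_h$ is a corner of $(T_h,\id_\bC)$. Moreover, $\|C_h\varphi-\varphi\|\leq ch$. Take $t=1/(2c)$ and $\gamma_n:=C_{t/n!}^{\,n!}$. Telescoping gives $\|\gamma_n\varphi-\varphi\|\leq1/2$. By Lemmas~\ref{LM32}~(2) and \ref{LM33}, a subsequence of $(\gamma_n)$ converges to a non-zero element of $\Gamma_t(T,\mathbf 1)$, a contradiction.
\end{proof}

\section{A semigroup with only instantaneous states}\label{SEC4}

Given $(\varepsilon_k)$, choose integers $1\leq k_1<k_2<\cdots$ with $\varepsilon_{k_n}\leq 2^{-n}/n$. Let $K_n$ have the orthonormal basis $e_0,\dots,e_{2k_n}$, and set
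\[
\pi_n:=(1-2^{-n})\kb{e_0}{e_0}+\frac{2^{-n}}{2k_n}\sum_{j=1}^{2k_n}\kb{e_j}{e_j},\qquad n\geq1.
\]
Realize $\cH$ as the infinite tensor product of the spaces $K_n$ with respect to the vectors $e_0$. Since $\sum_n2^{-n}<\infty$, the Borel--Cantelli lemma shows that the diagonal operator $\pi_{>n}:=\bigotimes_{j>n}\pi_j$ has trace one. So it is a faithful state on $\bigotimes_{j>n}K_j$. Define the channels
\[
R_n\rho:=(\Tr_{>n}\rho)\otimes\pi_{>n},\qquad n\geq0,
\]
where $\Tr_{>n}$ is the partial trace over the factors $K_j$, $j>n$. These maps have finite rank, and $R_nR_{n'}=R_{\min(n,n')}$. Furthermore, $R_n\to\id$ strongly, as one checks on the matrix units of the product basis.

For $t>0$, let $\zeta_t$ be a random variable with values in $\{0,1,\dots\}$ such that $\mathbf P(\zeta_t>n)=e^{-4^nt}$. Put $T_0:=\id$ and
\begin{equation}\label{eq:explicit}
T_t:=\sum_{n\geq0}\mathbf P(\zeta_t=n)R_n,\qquad t>0.
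\end{equation}
The minimum of independent copies of $\zeta_s$ and $\zeta_t$ has the law of $\zeta_{s+t}$, and $\zeta_t\to\infty$ in probability as $t\downarrow0$. Therefore $T\in\fS$.

\begin{proof}[Proof of Theorem~\ref{THM24}]
(1) Let $\pi:=\pi_{>0}$. Each $R_n^*$ is a conditional expectation that preserves $\pi$. It is therefore symmetric for $\Tr(\pi X^*Y)$, and so is $T_t^*$.

(2) For a state $\rho$, the operator norm of $R_j\rho$ is at most $\|\pi_{j+1}\|=1-2^{-j-1}$. Choose $n\geq0$ with $4^{-n-1}<t\leq4^{-n}$. Then $\mathbf P(\zeta_t\leq n)\geq1-e^{-1/4}>1/5$ and $2^{-n-1}\geq\sqrt t/2$. Hence
\[
\|T_t\rho\|\leq1-2^{-n-1}\mathbf P(\zeta_t\leq n)\leq1-\sqrt t/10.
\]

(3) Let $\cL$ be the generator and let $0\neq\rho\in\dom\cL$. By \eqref{eq:explicit}, $\|(\id-R_n)T_t\|\leq2e^{-4^nt}$. It follows that
\[
\|\rho-R_n\rho\|_1=\Big\|\int_0^\infty(\id-R_n)T_t\cL\rho\,dt\Big\|_1\leq2\cdot4^{-n}\|\cL\rho\|_1.
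\]
Up to the order of the factors, $R_{n-1}\rho=\rho'\otimes\pi_n$ with $\|\rho'\|_1=\|R_{n-1}\rho\|_1$. The singular values of this operator are the products $s_i(\rho')s_j(\pi_n)$. Deleting $k_n$ of them deletes at most $k_n$ for each fixed $i$, so
\[
d_{k_n}(R_{n-1}\rho)\geq\|\rho'\|_1\,d_{k_n}(\pi_n)\geq2^{-n-1}\|R_{n-1}\rho\|_1.
\]
The function $d_k$ is $1$-Lipschitz. Consequently, for all large $n$,
\[
d_{k_n}(\rho)\geq2^{-n-1}\|R_{n-1}\rho\|_1-8\cdot4^{-n}\|\cL\rho\|_1\geq2^{-n-2}\|\rho\|_1\geq\frac n4\,\varepsilon_{k_n}\|\rho\|_1.
\]

(4) Let $\delta$ be a corner of $(T_h,\id_\bC)$ with $h\leq1$. For unit vectors $a,\varphi$, \eqref{eq:CS} and the second assertion give
\[
|\ip a{\delta\varphi}|^2\leq\ip a{T_h(\kb\varphi\varphi)a}\leq1-\sqrt h/10.
\]
Hence every $\gamma\in\Gamma_t(T,\mathbf 1)$ satisfies $\|\gamma\|^2\leq(1-\sqrt{t/j}/10)^j$ for all $j\geq t$. Thus $\gamma=0$, and Corollary~\ref{COR35} applies.

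Finally, the series \eqref{eq:explicit} converges in norm, so $T_t$ and $T_t^*$ are compact for $t>0$. If $T^*$, or a tensor factor of it, were an $E_0$-semigroup on an infinite-dimensional space, then $T_t^*$ would be isometric on an infinite-dimensional subspace. This is impossible.
\end{proof}

\section{Corners of bounded generators}\label{SEC5}

In this section, $T$ has the generator \eqref{eq:GKLS} with bounded operators $G,M_1,\dots,M_l$. Similarly, $T'$ is given by $G',M'_1,\dots,M'_k$. We allow $l=0$ and $k=0$. For a $k\times l$ matrix $A$ and vectors $\xi\in\bC^k$, $\eta\in\bC^l$, define
\begin{equation}\label{eq:K}
\cK\rho:=G\rho+\rho G'^*+\sum_{p,q}A_{pq}M_q\rho M_p'^*+\sum_q\eta_qM_q\rho+\sum_p\xi_p\rho M_p'^*.
\end{equation}
The next lemma parallels the description of the contractive local cocycles of CCR flows in \cite{B01}. We include a proof because divisible corners are not assumed to lie on a continuous semigroup.

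\begin{lemma}\label{LM51}
Every non-zero $\gamma\in\Gamma_t(T,T')$ equals $ze^{-\kappa t}e^{t\cK}$, where $|z|=1$, $\kappa\geq0$, and $\cK$ is given by \eqref{eq:K} with
\begin{equation}\label{eq:par}
\|A\|\leq1,\qquad|\xi|^2\leq2\kappa,\qquad|\eta|^2\leq2\kappa.
\end{equation}
\end{lemma}
\begin{proof}
The Dyson series gives a dilation $\hat V_h$ of $T_h$ with the auxiliary space
\[
\bigoplus_{n\geq0}L^2(\{0<s_1<\cdots<s_n<h\})\otimes(\bC^l)^{\otimes n}.
\]
The $n$-th component of $\hat V_h\varphi$ is the function
\begin{equation}\label{eq:dyson}
(s_1,q_1,\dots,s_n,q_n)\mapsto e^{(h-s_n)G}M_{q_n}\cdots e^{(s_2-s_1)G}M_{q_1}e^{s_1G}\varphi.
\end{equation}
Let $f_0$ be the vector $1$ in the summand $n=0$. For $1\leq q\leq l$, let $f_q$ be the constant function $h^{-1/2}$ in the $q$-th coordinate of the summand $n=1$. These vectors are orthonormal, and as $h\downarrow0$,
\begin{equation}\label{eq:Vh}
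\hat V_h\varphi=e^{hG}\varphi\otimes f_0+\sqrt h\sum_qM_q\varphi\otimes f_q+Z_h\varphi,\qquad\|Z_h\|=O(h),
\end{equation}
where $(1\otimes\langle f_0|)Z_h=0$. The same holds for $T'$.

Let $\delta$ be a corner of $(T_h,T'_h)$, given by a contraction $D$ for these dilations. After multiplying $\delta$ by a number of modulus one, we may write $\ip{f'_0}{Df_0}=1-\kappa h\in[0,1]$. The component of $Df_0$ orthogonal to $f'_0$ has squared norm at most $1-(1-\kappa h)^2\leq2\kappa h$. So does the component of $D^*f'_0$ orthogonal to $f_0$. Hence the parameters
\[
A_{pq}:=\ip{f'_p}{Df_q},\qquad\xi_p:=h^{-1/2}\ip{f'_p}{Df_0},\qquad\eta_q:=h^{-1/2}\ip{f'_0}{Df_q}
\]
satisfy \eqref{eq:par}. Now insert \eqref{eq:Vh} into \eqref{eq:corner}. The terms that pair $Z_h$ with $f'_0$, or $Z'_h$ with $f_0$, are $O(h\sqrt{\kappa h})$. The other terms containing $Z_h$ or $Z'_h$ are $O(h^{3/2})$. Therefore, in operator norm,
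\begin{equation}\label{eq:delta}
\delta=(1-\kappa h)\,\id+h\cK+O\big((1+\kappa)h^{3/2}\big),
\end{equation}
with a constant independent of $\delta$. Since $\|\cK\|\leq C(1+\sqrt\kappa)$, it follows that $\|\delta\|\leq1-\kappa h/2+Ch$ for small $h$.

Apply this to a $j$-th root of $\gamma$, with $h=t/j$, and denote the resulting value of $\kappa$ by $\kappa_j$. We get $0<\|\gamma\|\leq e^{t(C-\kappa_j/2)}$ for large $j$, so $(\kappa_j)$ is bounded. Along a subsequence, all the parameters converge, and so do the $j$-th powers of the removed phases. Taking $j$-th powers in \eqref{eq:delta} and passing to the limit proves the lemma.
\end{proof}

The constants in this proof depend on the size of the generators. We also need a bound that remains useful when the generators become large. Put
\[
\cL_+\rho:=G\rho+\rho G^*+7\sum_qM_q\rho M_q^*,
\]
and define $\cL'_+$ in the same way.

\begin{lemma}\label{LM52}
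If \eqref{eq:par} holds, then for all vectors $\varphi,\varphi'$,
\[
\big\|e^{-\kappa t}e^{t\cK}(\kb\varphi{\varphi'})\big\|_1^2\leq e^{-\kappa t}\,\Tr\big[e^{t\cL_+}(\kb\varphi\varphi)\big]\,\Tr\big[e^{t\cL'_+}(\kb{\varphi'}{\varphi'})\big].
\]
\end{lemma}
\begin{proof}
Let $M_0$ and $M'_0$ be $\sqrt{\kappa/18}$ times the identity. Then
\[
\cK\rho=G\rho+\rho G'^*+\sum_{p,q\geq0}\hat A_{pq}M_q\rho M_p'^*,
\]
where $\hat A$ is $A$ bordered by $\hat A_{00}=0$, the row $\sqrt{18/\kappa}\,\eta$ and the column $\sqrt{18/\kappa}\,\xi$. (The border is zero if $\kappa=0$.) This row and this column have norm at most $6$, so $\|\hat A\|\leq7$.

Let $x_n$ be the vector \eqref{eq:dyson} with $h=t$ and with the index $0$ allowed, and define $x'_n$ likewise. The $n$-th term of the Dyson series of $e^{t\cK}(\kb\varphi{\varphi'})$ is a partial trace of $\kb{(1\otimes\hat A^{\otimes n})x_n}{x'_n}$. Its trace norm is at most $7^n\|x_n\|\|x'_n\|$. Again by the Dyson series,
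\[
\sum_n7^n\|x_n\|^2=e^{7\kappa t/18}\Tr\big[e^{t\cL_+}(\kb\varphi\varphi)\big].
\]
The assertion follows from the Cauchy--Schwarz inequality, because $7/18<1/2$.
\end{proof}

\section{Approximation by fast death chains}\label{SEC6}

Call $T\in\fS$ \emph{elementary} if its generator can be written as
\begin{equation}\label{eq:elem}
\cL\rho=-\ii[H,\rho]+\sum_{j=2}^m\big(2L_j\rho L_j^*-L_j^*L_j\rho-\rho L_j^*L_j\big)
\end{equation}
with finitely many bounded operators $H=H^*$ and $L_2,\dots,L_m$. The index $j$ will be the length of a burst, and it is important that it starts from $2$.

\begin{lemma}\label{LM61}
Elementary semigroups are dense in $\fS$.
\end{lemma}
\begin{proof}
Let $T\in\fS$ have the generator $\cL$. For $\mu>0$, the map $\Phi_\mu:=\mu(\mu-\cL)^{-1}$ is a channel. The Yosida approximations $e^{t\mu(\Phi_\mu-\id)}$ converge to $T$ in $\fS$ as $\mu\to\infty$. For fixed $\mu$, write $\Phi_\mu\rho=\sum_jX_j\rho X_j^*$ with $\sum_jX_j^*X_j=1$. The elementary generators
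\[
\rho\mapsto\frac\mu2\sum_{j\leq n}\big(2X_j\rho X_j^*-X_j^*X_j\rho-\rho X_j^*X_j\big)
\]
are uniformly bounded and converge strongly to $\mu(\Phi_\mu-\id)$. Hence their semigroups converge in $\fS$.
\end{proof}

Fix a representation \eqref{eq:elem}. Let $|0\rangle,\dots,|m\rangle$ be the standard basis of $\bC^{m+1}$. On $\cH\otimes\bC^{m+1}$, set
\[
N:=1\otimes\sum_{j=1}^m\kb{j-1}j,\qquad B:=\sum_{j=2}^mL_j\otimes\kb j0.
\]
For $\lambda\geq1$, let $S$ be the dynamical semigroup on $\cH\otimes\bC^{m+1}$ whose generator is \eqref{eq:GKLS} with the single jump operator $M$, where
\begin{equation}\label{eq:S}
M:=\sqrt2\,\lambda N,\qquad G:=-\ii H\otimes1+\lambda(B-B^*)-\lambda^2N^*N.
\end{equation}
Coupling to a strongly damped ancilla is a familiar way to produce a prescribed jump; see, e.g., \cite{VWC09}. Here all jumps share one ladder, and we have to compute the effect of this on corners.

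Let $T^1,\dots,T^r$ be elementary, represented as in \eqref{eq:elem} with a common $m$. Let $S^1,\dots,S^r$ be the semigroups just defined, with a common $\lambda$. Fix words $\alpha,\beta$ of lengths $l,k$, not both empty. We write $H_q,L_{q,j},B_q,N_q$ for the operators belonging to the letter $\alpha_q$ and acting on the $q$-th factor. The operators $H'_p,L'_{p,j},B'_p,N'_p$ are defined in the same way from $\beta$. Then $S^\alpha$ and $S^\beta$ are as in Section~\ref{SEC5}, with the jump operators $\sqrt2\lambda N_q$ and $\sqrt2\lambda N'_p$.

After regrouping the factors, corners of $(S^\alpha_t,S^\beta_t)$ act on the sums of operators $\rho\otimes\kb uv$, where $\rho\in\cT(\cH^{\otimes k},\cH^{\otimes l})$, $u\in\{0,\dots,m\}^l$ and $v\in\{0,\dots,m\}^k$. Let $J\rho:=\rho\otimes\kb00$. For a $k\times l$ matrix $A$, define
\begin{equation}\label{eq:LA}
\begin{aligned}
\cL^A\rho:={}&-\sum_q\Big(\ii H_q+\sum_jL_{q,j}^*L_{q,j}\Big)\rho+\sum_p\rho\Big(\ii H'_p-\sum_jL_{p,j}'^*L'_{p,j}\Big)\\
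&+2\sum_{p,q,j}(A_{pq})^jL_{q,j}\rho L_{p,j}'^*.
\end{aligned}
\end{equation}

\begin{proposition}\label{PRO62}
Let $\cK$ be the operator \eqref{eq:K} for the pair $(S^\alpha,S^\beta)$. For all $\tau,R>0$,
\[
\lim_{\lambda\to\infty}\big\|e^{t\cK}J-Je^{t\cL^A}\big\|=0,
\]
uniformly in $0\leq t\leq\tau$, $\|A\|\leq7$ and $|\xi|,|\eta|\leq R$.
\end{proposition}
\begin{proof}
By \eqref{eq:K} and \eqref{eq:S}, $\cK=\lambda^2\cK_2+\lambda\cK_1+\cK_0$, where
\begin{align*}
\cK_2\omega&=-\sum_qN_q^*N_q\omega-\sum_p\omega N_p'^*N'_p+2\sum_{p,q}A_{pq}N_q\omega N_p'^*,\\
\cK_1\omega&=\sum_q\big(B_q-B_q^*+\sqrt2\,\eta_qN_q\big)\omega+\sum_p\omega\big(B_p'^*-B'_p+\sqrt2\,\xi_pN_p'^*\big),\\
\cK_0\omega&=-\ii\sum_qH_q\omega+\ii\sum_p\omega H'_p.
\end{align*}
We verify the hypotheses of Lemma~\ref{LMA} and compute the limit that it gives.

Firstly, $\cK_2$ acts only on the finite-dimensional factor spanned by the operators $\kb uv$. Let $\#u$ be the number of non-zero coordinates of $u$, and let $\epsilon_q$ be the $q$-th unit multi-index. Then
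\begin{equation}\label{eq:K2}
\cK_2\kb uv=-(\#u+\#v)\kb uv+2\sum_{p,q:\ u_q>0,\,v_p>0}A_{pq}\kb{u-\epsilon_q}{v-\epsilon_p}.
\end{equation}
This matrix is triangular, and its diagonal does not depend on $A$. The eigenvalue $0$ is algebraically simple, with eigenvector $\kb00$, and all other eigenvalues are at most $-1$. Let $\Pi$ be the Riesz projection at $0$. Then $\cK_2\Pi=\Pi\cK_2=0$, and $\Pi$ has the same range as $J$. Integrating the resolvent over fixed contours, we obtain
\[
\|\Pi\|\leq C,\qquad\|e^{s\cK_2}(\id-\Pi)\|\leq Ce^{-s/2},\quad s\geq0,
\]
uniformly on the compact set $\|A\|\leq7$.

Secondly, write $\Pi(\rho\otimes\kb uv)=f(u,v)J\rho$, so that $f(0,0)=1$. By \eqref{eq:K2} and $\Pi\cK_2=0$, we have $f(u,v)=0$ if exactly one of $u,v$ is zero. For $j,j'\geq1$, the same identities give
\[
f(j\epsilon_q,j'\epsilon_p)=A_{pq}\,f\big((j-1)\epsilon_q,(j'-1)\epsilon_p\big).
\]
Hence $f(j\epsilon_q,j'\epsilon_p)$ equals $(A_{pq})^j$ if $j=j'$, and it vanishes otherwise.

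Thirdly, $N$ and $B^*$ vanish on $\cH\otimes|0\rangle$. Therefore
\begin{equation}\label{eq:K1J}
\cK_1J\rho=\sum_{q,j}L_{q,j}\rho\otimes\kb{j\epsilon_q}0+\sum_{p,j}\rho L_{p,j}'^*\otimes\kb0{j\epsilon_p}.
\end{equation}
This shows that $\Pi\cK_1\Pi=0$ and $\cK_2\cK_1\Pi=-\cK_1\Pi$. So Lemma~\ref{LMA} applies, with a constant that is uniform in the parameters.

Finally, we apply $\Pi\cK_1$ to a term $L_{q,j}\rho\otimes\kb{j\epsilon_q}0$ of \eqref{eq:K1J}. Left multiplication leaves $v=0$, so it contributes only if it produces $u=0$. The operator $N_q$ does not do this, because $j\geq2$. Only $-B_q^*$ does, and it contributes $-J(L_{q,j}^*L_{q,j}\rho)$. Among the right multiplications, only the operators $B_p'^*$ give a non-zero result. They contribute $\sum_p(A_{pq})^jJ(L_{q,j}\rho L_{p,j}'^*)$. The second sum in \eqref{eq:K1J} is treated symmetrically. Altogether,
\[
\Pi(\cK_0+\cK_1^2)J=J\cL^A,
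\]
and the assertion follows from Lemma~\ref{LMA}.
\end{proof}

Taking $\alpha=\beta=(\nu)$, $A=1$ and $\xi=\eta=0$, we obtain in particular
\begin{equation}\label{eq:SJ}
\lim_{\lambda\to\infty}\sup_{t\leq\tau}\|S^\nu_tJ-JT^\nu_t\|=0,\qquad1\leq\nu\leq r.
\end{equation}
The next result covers all divisible corners, with no restriction on their parameters.

\begin{corollary}\label{COR63}
Let $b\geq1$ and $\varepsilon>0$. The following holds for all sufficiently large $\lambda$. For every $t\in[1/b,b]$ and every $\gamma\in\Gamma_t(S^\alpha,S^\beta)$, there are a scalar $z$ and a matrix $A$ with $|z|\leq1$ and $\|A\|\leq1$ such that
\[
\big\|\gamma J-zJe^{t\cL^A}\big\|\leq\varepsilon.
\]
\end{corollary}
\begin{proof}
We may assume that $\gamma\neq0$ and represent it as in Lemma~\ref{LM51}. The operator $\cL_+$ of $S^\alpha$ is the operator \eqref{eq:K} for the pair $(S^\alpha,S^\alpha)$, with $A$ equal to $7$ times the identity and $\xi=\eta=0$. (It is zero if $\alpha$ is empty.) By Proposition~\ref{PRO62}, $\|e^{t\cL_+}J\|\leq C$ for $t\leq b$ and all large $\lambda$, with $C$ independent of $\lambda$. The same holds for $\cL'_+$. The norm of a map on the trace class can be computed on operators of rank one, so Lemma~\ref{LM52} yields
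\[
\|\gamma J\|\leq Ce^{-\kappa/(2b)}.
\]
Choose $\kappa_0$ with $Ce^{-\kappa_0/(2b)}\leq\varepsilon$. If $\kappa\geq\kappa_0$, take $z=0$. If $\kappa<\kappa_0$, then $|\xi|,|\eta|\leq\sqrt{2\kappa_0}$ and Proposition~\ref{PRO62} applies, the factor $e^{-\kappa t}$ being absorbed in $z$.
\end{proof}

\section{Rigidity of generic semigroups}\label{SEC7}

Let $\bT\in\fS^r$, and let $\sigma$ be a matching from $\alpha$ to $\beta$. Denote by $W_\sigma:\cH^{\otimes l}\to\cH^{\otimes k}$ the corresponding permutation of the factors. The product dilations satisfy $(W_\sigma\otimes U^\sigma_t)V^\alpha_t=V^\beta_tW_\sigma$. Hence the corners of the morphism $U^\sigma$ are
\begin{equation}\label{eq:theta}
\theta^\sigma_t\rho=T^\alpha_t(\rho W_\sigma)W_\sigma^*.
\end{equation}
They form a strongly continuous semigroup of non-zero maps, and $\theta^\sigma_t$ is strongly continuous as a function of $(t,\bT)$. Put
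\[
\Theta^{\alpha,\beta}_t(\bT):=\{0\}\cup\{z\theta^\sigma_t:\ |z|\leq1,\ \sigma\text{ is a matching from }\alpha\text{ to }\beta\}.
\]

\begin{definition}
A tuple $\bT\in\fS^r$ is \emph{rigid} if $\Gamma_t(T^\alpha,T^\beta)\subset\Theta_t^{\alpha,\beta}(\bT)$ for all words $\alpha,\beta$ and all $t>0$.
\end{definition}

The matrix of a matching $\sigma$ has the entry $A_{pq}=1$ if $p=\sigma(q)$, and $0$ otherwise. Recall that the letters are positive integers. For a $k\times l$ matrix $A$, define
\[
\chi(A):=\sum_{j=2}^3\Big(\sum_q\alpha_q^2+\sum_p\beta_p^2-2\sum_{p,q}\alpha_q\beta_p(A_{pq})^j\Big).
\]

\begin{lemma}\label{LM72}
If $\|A\|\leq1$, then $\re\chi(A)\geq0$. If equality holds, then $A$ is the matrix of a matching from $\alpha$ to $\beta$.
\end{lemma}
\begin{proof}
For $j=2,3$,
\[
2\alpha_q\beta_p\re\big[(A_{pq})^j\big]\leq2\alpha_q\beta_p|A_{pq}|^2\leq(\alpha_q^2+\beta_p^2)|A_{pq}|^2.
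\]
Every row and every column of $A$ has Euclidean norm at most one. Summation over $p,q$ gives the inequality. In the case of equality, all rows and columns have norm one, and each non-zero entry satisfies $\alpha_q=\beta_p$ and $(A_{pq})^2=(A_{pq})^3=|A_{pq}|^2$. Such an entry equals $1$. Hence every row and every column contains exactly one non-zero entry.
\end{proof}

We come to the main step of the paper.

\begin{theorem}\label{THM73}
The rigid tuples form a dense $G_\delta$ subset of $\fS^r$.
\end{theorem}
\begin{proof}
Fix words $\alpha,\beta$ and an integer $b\geq1$. If both words are empty, the required inclusion always holds, so we exclude this case. Abbreviate $\Theta_t:=\Theta^{\alpha,\beta}_t$. Let $d$ be a metric for strong convergence on the contractions of $\cT(\cH^{\otimes k},\cH^{\otimes l})$. Let $\fB$ be the set of all $\bT\in\fS^r$ for which
\begin{equation}\label{eq:bad}
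d(\gamma,\Theta_t(\bT))\geq1/b\quad\text{for some }t\in[1/b,b]\text{ and }\gamma\in\Gamma_t(T^\alpha,T^\beta).
\end{equation}
Each $\Theta_t(\bT)$ is compact. So the set of non-rigid tuples is the union of the countably many sets $\fB$. By Baire's theorem, it suffices to show that $\fB$ is closed and has empty interior.

\emph{Step 1: $\fB$ is closed.} Let $\bT_n\in\fB$ converge to $\bT$, and let $t_n,\gamma_n$ satisfy \eqref{eq:bad} for $\bT_n$. By Lemma~\ref{LM33}, we may pass to a subsequence such that $t_n\to t$ and $\gamma_n\to\gamma\in\Gamma_t(T^\alpha,T^\beta)$. By \eqref{eq:theta}, every element of $\Theta_t(\bT)$ is a limit of elements of $\Theta_{t_n}(\bT_n)$. Hence
\begin{equation}\label{eq:far}
d(\gamma,\Theta_t(\bT))\geq1/b,
\end{equation}
and $\bT\in\fB$.

\emph{Step 2: an approximating sequence.} Suppose that the interior of $\fB$ is not empty. By Lemma~\ref{LM61}, it contains a tuple $\bT$ of elementary semigroups. Represent them as in \eqref{eq:elem}, with a common $m$ and with $L_2=L_3=0$. Let $\cL^A$ be the operator \eqref{eq:LA} for this representation.

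For $n\geq1$, replace both $L_2$ and $L_3$ in the representation of $T^\nu$ by $n\nu$ times the identity. This does not change the generator \eqref{eq:elem}. It changes the operator \eqref{eq:LA} into $\cL^A-n^2\chi(A)\,\id$. Let $S^1_{(n)},\dots,S^r_{(n)}$ be the semigroups \eqref{eq:S} built from the new representations. We choose $\lambda=\lambda_n$ so large that Corollary~\ref{COR63} holds with $\varepsilon=1/n$ and, by \eqref{eq:SJ},
\begin{equation}\label{eq:close}
\sup_{t\leq n}\|S^\nu_{(n),t}J-JT^\nu_t\|\leq1/n,\qquad1\leq\nu\leq r.
\end{equation}

Choose unitaries $O_n:\cH\to\cH\otimes\bC^{m+1}$ such that $O_n\varphi=\varphi\otimes|0\rangle$ for the first $n$ vectors $\varphi$ of a fixed orthonormal basis. Define the surjective isometries
\[
J_n\rho:=O_n^{\otimes l}\rho\,(O_n^{\otimes k})^*.
\]
As with $J$, we use the same symbol when $k=l=1$. In both cases $J_n\to J$ strongly. Let $\bT_n\in\fS^r$ consist of the semigroups $J_n^{-1}S^\nu_{(n)}J_n$. By \eqref{eq:close}, for $t\leq n$,
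\[
\|J_n^{-1}S^\nu_{(n),t}J_n\rho-T^\nu_t\rho\|_1\leq\|(J_n-J)\rho\|_1+\frac{\|\rho\|_1}n+\|(J-J_n)T^\nu_t\rho\|_1.
\]
The sets $\{T^\nu_t\rho:t\leq\tau\}$ are compact, so $\bT_n\to\bT$.

\emph{Step 3: the contradiction.} For large $n$, we have $\bT_n\in\fB$. Take $t_n\to t$ and $\gamma_n\to\gamma$ along a subsequence as in Step~1, so that \eqref{eq:far} holds. The map $J_n\gamma_nJ_n^{-1}$ belongs to $\Gamma_{t_n}(S^\alpha_{(n)},S^\beta_{(n)})$. By the choice of $\lambda_n$, there are $|z_n|\leq1$ and $\|A_n\|\leq1$ such that
\[
\big\|J_n\gamma_nJ_n^{-1}J-w_nJe^{t_n\cL^{A_n}}\big\|\leq\frac1n,\qquad w_n:=z_ne^{-t_nn^2\chi(A_n)}.
\]
Lemma~\ref{LM72} gives $|w_n|\leq1$. Passing to a further subsequence, assume that $w_n\to w$ and $A_n\to A$. Apply $J_n^{-1}$ on the left, and note that $J_n^{-1}J\to\id$ strongly. We obtain
\[
\gamma=we^{t\cL^A}.
\]
If $w=0$, then $\gamma=0\in\Theta_t(\bT)$. If $w\neq0$, then $n^2\re\chi(A_n)$ is bounded, because $t_n\geq1/b$. Hence $\re\chi(A)=0$, and by Lemma~\ref{LM72}, $A$ is the matrix of a matching $\sigma$. For this matrix, \eqref{eq:LA} is the generator of the semigroup \eqref{eq:theta}. So $\gamma=w\theta^\sigma_t\in\Theta_t(\bT)$. Both cases contradict \eqref{eq:far}.
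\end{proof}

\section{Morphisms, factorizations and generators}\label{SEC8}

By Theorem~\ref{THM73}, it suffices to prove the generic statements of Section~\ref{SEC2} for rigid tuples.

\begin{proof}[Proof of Theorem~\ref{THM21}]
Let $\bT$ be rigid, and let $(\gamma_t)$ be the corners of a non-zero morphism $D:E^\alpha\to E^\beta$. By Lemma~\ref{LM34}, they are divisible and are not all zero. Hence a matching exists, and for each $t>0$ we can write $\gamma_t=y_t\theta_t^{\sigma(t)}$ with $|y_t|\leq1$. There are finitely many matchings, so there are a matching $\sigma$ and a sequence $s_n\downarrow0$ with $\sigma(s_n)=\sigma$.

Fix $t>0$. Write $t=j_ns_n+h_n$ with an integer $j_n\geq0$ and $0<h_n\leq s_n$. The semigroup property gives
\[
\gamma_t=w_n\,\theta^\sigma_{t-h_n}\theta^{\sigma(h_n)}_{h_n},\qquad|w_n|\leq1.
\]
Each of the semigroups \eqref{eq:theta} is strongly continuous. Passing to a subsequence along which $w_n$ converges, we get $\gamma_t=z_t\theta^\sigma_t$ with $|z_t|\leq1$. Since $\theta^\sigma_t\neq0$ for all $t$, it follows that $z_{s+t}=z_sz_t$. Now $D$ and $(z_tU^\sigma_t)$ are morphisms with the same corners. They coincide by Lemma~\ref{LM34}.
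\end{proof}

\begin{proof}[Proof of Theorem~\ref{THM23}]
Let $T$ be rigid, with $r=1$. There is no matching from the word $(1)$ to the empty word. Hence $\Gamma_t(T,\mathbf 1)=\{0\}$ for all $t$, and Corollary~\ref{COR35} gives (2) and (3).

Let $(\Psi_t)$ be a semigroup as in (1). Since $\Psi_t$ is completely positive, the Cauchy--Schwarz inequality gives \eqref{eq:CS} with $\Psi_t$ in place of $\gamma$, $\Phi$ and $\Phi'$. Since $T_t-\Psi_t$ is completely positive, the right-hand side does not decrease when $\Psi_t$ is replaced there by $T_t$. So each $\Psi_t$ is a corner of $(T_t,T_t)$, and hence $\Psi_t\in\Gamma_t(T,T)$. Rigidity gives $\Psi_t=z_tT_t$. Here $z_t=\Tr\Psi_t\rho$ for any state $\rho$. Thus $z$ is continuous and multiplicative, with $z_0=1$ and $0\leq z_t\leq1$. This proves (1).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{COR22}]
We begin with (3). Identify $E^\alpha$ with $X\otimes Y$, and let $D$ be the automorphism of $E^\alpha\otimes E^\alpha$ that exchanges the two copies of $X$. By Theorem~\ref{THM21}, $D_t=z_tU^\sigma_t$ for a permutation $\sigma$ of $\{1,\dots,2l\}$. Let $\mathcal N_t:=\cB(E^\alpha_t)\otimes1$. By the definition of $D$, the algebra $\mathcal N_t\cap D_t\mathcal N_tD_t^*$ consists of the operators on the first copy of $Y_t$. On the other hand, it equals $\mathcal N_t\cap U^\sigma_t\mathcal N_t(U^\sigma_t)^*$, which consists of the operators on the factors with indices in
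\[
I:=\{1,\dots,l\}\cap\sigma(\{1,\dots,l\}).
\]

(1) The system $E$ is of type III by Corollary~\ref{COR35}, and in particular it is non-trivial. Apply (3) with $l=1$. If $I$ is empty, then $Y$ is trivial, and otherwise $X$ is trivial. So $E$ is prime. The projections onto a non-zero subsystem form a non-zero morphism from $E$ to $E$. They are therefore scalars, and the subsystem is $E$.

(2) An automorphism has the form $z_tU^\sigma_t$, where $z$ is measurable, multiplicative and of modulus one. Hence $z_t=e^{\ii ct}$ for some $c\in\bR$. Since $\dim E_t>1$, distinct pairs $(c,\sigma)$ give distinct automorphisms.

(4) We use the Kuratowski--Mycielski theorem \cite[Theorem~19.1]{K95}. It states that if $\fS$ is a non-empty Polish space without isolated points and a comeagre subset of $\fS^r$ is given for every $r$, then $\fS$ contains a Cantor set all of whose $r$-tuples of distinct points lie in the given subsets. Our space has no isolated points, because the paths $s\mapsto(T_{st})_{t\geq0}$, $0\leq s\leq1$, show that it is connected. So there is a Cantor set all of whose tuples of distinct points are rigid. Their product systems are prime of type III by the proof of (1). By the proof of Theorem~\ref{THM21}, an isomorphism between two finite tensor products of them yields a matching of the factors.
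\end{proof}

\appendix

\section{Elimination of a fast variable}\label{APPA}

The following estimate is a simple case of the second order averaging of semigroups, which goes back to Kurtz \cite{K73}. See \cite{BHS08} for its use in quantum stochastic models. We prove it because we need its uniformity.

\begin{lemma}\label{LMA}
Let $\cK_0,\cK_1,\cK_2$ and $\Pi=\Pi^2$ be operators of norm at most $c$ on a Banach space. Assume that
\[
\cK_2\Pi=\Pi\cK_2=0,\qquad\Pi\cK_1\Pi=0,\qquad\cK_2\cK_1\Pi=-\cK_1\Pi,
\]
and that $\|e^{s\cK_2}(\id-\Pi)\|\leq ce^{-s/2}$ for $s\geq0$. Put
\[
\cK:=\lambda^2\cK_2+\lambda\cK_1+\cK_0,\qquad\cK_\infty:=\Pi(\cK_0+\cK_1^2)\Pi.
\]
For every $\tau>0$, there are constants $C$ and $\lambda_0$, depending only on $c$ and $\tau$, such that
\[
\|e^{t\cK}\Pi-e^{t\cK_\infty}\Pi\|\leq C/\lambda,\qquad0\leq t\leq\tau,\quad\lambda\geq\lambda_0.
\]
\end{lemma}
\begin{proof}
Assume that $\lambda\geq1$. We first bound $e^{t\cK}$. For $\|u_0\|\leq1$, set $u(t):=e^{t\cK}u_0$, $x:=\Pi u$, $y:=u-x$ and $g(t):=\sup_{s\leq t}\|u(s)\|$. Duhamel's formula gives
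\[
y(t)=e^{t\lambda^2\cK_2}(\id-\Pi)u_0+\int_0^te^{(t-s)\lambda^2\cK_2}(\id-\Pi)(\lambda\cK_1+\cK_0)u(s)\,ds.
\]
Hence $\|y(t)\|\leq Ce^{-\lambda^2t/2}+Cg(t)/\lambda$. Since $\Pi\cK_2=0$ and $\Pi\cK_1\Pi=0$, we have $x'=\Pi\cK_0u+\lambda\Pi\cK_1y$. It follows that $\|x(t)\|\leq C+C\int_0^tg(s)\,ds$. Therefore
\[
g(t)\leq C+\frac C\lambda\,g(t)+C\int_0^tg(s)\,ds.
\]
For large $\lambda$, Gronwall's inequality yields $\sup_{t\leq\tau}\|e^{t\cK}\|\leq C$.

Next, let $Z:=\int_0^\infty e^{s\cK_2}(\id-\Pi)\,ds$, so that $\|Z\|\leq2c$ and $\cK_2Z=-(\id-\Pi)$. Define
\[
Y:=\Pi+\lambda^{-1}\cK_1\Pi+\lambda^{-2}Z(\cK_0+\cK_1^2)\Pi.
\]
In $\cK Y$, the terms of orders $\lambda^2$ and $\lambda$ vanish by assumption, and the term of order one is $\cK_\infty$. Since $\|Y-\Pi\|\leq C/\lambda$, we get $\|\cK Y-Y\cK_\infty\|\leq C/\lambda$. Hence
\[
e^{t\cK}Y-Ye^{t\cK_\infty}=\int_0^te^{(t-s)\cK}(\cK Y-Y\cK_\infty)e^{s\cK_\infty}\,ds
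\]
has norm at most $C/\lambda$. It remains to replace $Y$ by $\Pi$, which commutes with $\cK_\infty$.
\end{proof}

\end{document}
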